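\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Suitable weak solutions of the 4-D NSE]{Suitable weak solutions
of the four-dimensional Navier-Stokes equations: generic existence and
global partial regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible Navier-Stokes equations in $\bR^4$ with
arbitrary data of finite energy. For every datum and a residual set of
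smooth forces, there is a global weak solution satisfying the local
energy inequality. For every smooth force, zero included, there is a
global Leray-Hopf solution whose singular set has two-dimensional
parabolic Hausdorff measure zero.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem for the incompressible
Navier-Stokes equations in {\em four} space dimensions,
\begin{equation}\label{NS}
u_t+u\cdot\nabla u-\Delta u+\nabla p=f,\quad \text{div}\,u=0,\quad
u(\cdot,0)=a,
\end{equation}
in $\bR^4\times(0,\infty)$. The datum $a$ is any divergence free field
in $L_2$, and the force $f$ is smooth. Global weak solutions are
provided by the method of J. Leray \cite{Leray}. We ask whether one of
them satisfies the local energy inequality, and how small its singular
set can be.

In three dimensions, following the work of V. Scheffer \cite{Sch1},
L. Caffarelli, R. Kohn and L. Nirenberg \cite{CKN} proved two things.
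Every datum of finite energy gives rise to a {\em suitable weak
solution}, that is, one satisfying the local energy inequality. And
the singular set of such a solution has zero 1-D parabolic Hausdorff
measure. Other proofs of the second statement were given by F. Lin
\cite{Lin} and by O. Ladyzhenskaya and G. Seregin \cite{LS}.

In four dimensions, Scheffer \cite{Sch2} constructed weak solutions
whose singular set has finite 3-D Hausdorff measure. H. Dong and D. Du
\cite{DD} showed that the singular set of a classical solution at its
first blow-up time has zero 2-D measure. Dong and X. Gu \cite{DG}, and
Y. Wang and G. Wu \cite{WW}, extended this to the whole singular set
of a suitable weak solution, assuming that such a solution is given.
B. Wu \cite{Wu} constructed global weak solutions satisfying weaker
inequalities, which contain concentration measures, and proved that
their singular set has {\em finite} 2-D parabolic measure.

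\begin{remark}
The existence of suitable weak solutions in four dimensions is the
problem raised in \cite[Remark 1.1]{DD}. The energy bounds control the
space-time $L_3$ norm, which is just enough to define the energy flux.
But they give no compactness in this norm, so approximate solutions
may carry a flux that is invisible in the limit.
\end{remark}

We prove two main results. The first solves the existence problem for
generic forces: for every datum, a global suitable weak solution exists
for all smooth forces outside a set of first Baire category. The second
has no exceptional set. For every datum and every smooth force, in
particular for $f=0$, there is a global Leray-Hopf solution whose
singular set has {\em zero} 2-D parabolic measure. This is the full
conclusion of Caffarelli, Kohn and Nirenberg on the size of the
singular set. In the whole space it contains the estimate of \cite{DD},
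and for smooth forces it improves that of \cite{Wu}.

\begin{remark}
We do not obtain the local energy inequality for a prescribed force.
For $f=0$ that question remains open; Theorem \ref{thm3} reduces it to
right continuity in $L_2$. On the other hand, our first result does not
come from generic smoothness of solutions, which is unknown. The
density of forces with strong solutions is known in much weaker norms
\cite{SvW}, and in three dimensions smooth forces can produce blow-up
\cite{OAI,LR}.
\end{remark}

The proof does not rule out concentration in $L_3$. We show instead
that concentration can violate the local energy inequality only when
energy disappears at some instant and returns immediately afterwards.
One such event is removed by restarting the solution. However, these
events may accumulate from the right, each restart changes the whole
future, and a limit of restarted solutions may have new events. To get
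around this we take a {\em minimal} closed family of solutions which
is stable under restarting and under splicing at regular times. The
splicing costs a small change of the force. In the minimal family the
right continuous solutions are residual, and so are their forces.

\begin{remark}
Several ingredients have precedents. The concentration estimate
\eqref{conc} is due to Wu \cite{Wu}. Gluing solutions is the basis of
Krylov-type selections, see \cite{FR}. Restarting in order to discard
an energy defect is used for the compressible Euler equations in
\cite{BFH,Fe}. The Baire category method is familiar from differential
inclusions, see \cite{DLS}. Right continuity of Leray-Hopf solutions is
discussed in \cite{CF}; a construction of right continuous solutions in
three dimensions is proposed in \cite{Kas}, which we do not use.
\end{remark}

Section \ref{Sec2} contains the main theorems and the steps of their
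proof. In Section \ref{Sec3} we study a compact class of weak solutions.
The selection argument, which is the heart of the paper, is in Section
\ref{Sec4}. The theorems are proved in Section \ref{Sec5}.

We write $z=(x,t)$ for points of space-time and sum over repeated
indices. The norm and inner product of $L_2(\bR^4)$ are $\|\cdot\|$ and
$(\cdot,\cdot)$, and $\|\cdot\|_\infty$ is the supremum over space and
time. The letter $N$ stands for constants which may change from line to
line. A set is {\em residual} if its complement is meager.

\section{Setting and main results}\label{Sec2}

Let $H$ be the space of divergence free fields in $L_2(\bR^4)$, let
$V^m=H\cap W^m_2$, and let $V^\infty=\bigcap_mV^m$. A field is
{\em smooth} on a time interval if it is a $C^\infty$ map from this
interval into $V^\infty$. {\em Smooth convergence} is locally uniform
convergence of all time derivatives in every $V^m$. For $s\ge0$, let
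$\cF_s$ be the separable Fr\'echet space of smooth fields on
$[s,\infty)$ such that
$$
\sup_{t\ge s}\,(1+t)^m\|\partial_t^jf(t)\|_{W^m_2}<\infty
\quad\text{for all }j,m\ge0.
$$
This is our space of forces. A gradient part of a force can be moved
into the pressure.

A {\em weak solution} on $[s,\infty)$, or on a compact interval, is a
bounded weakly continuous map $u$ into $H$, with $\nabla u\in L_2$ in
space-time, which satisfies the equations in \eqref{NS} in the sense
of distributions with $p=R_iR_j(u_iu_j)$. Here $R_i$ are the Riesz
transforms. By the inequality
\begin{equation}\label{GN}
\int_{\bR^4}|v|^3\,dx\le N\|v\|\,\|\nabla v\|^2,
\end{equation}
we have $u\in L_3$ and $p\in L_{3/2}$. Let $\Psi$ be the set of
nonnegative functions in $C^\infty(\bR^4\times\bR)$ which are bounded
together with all their derivatives. For $\psi\in\Psi$ and $\tau\le t$
put
\begin{multline*}
I_\psi(\tau,t)=\frac12\int_{\bR^4}|u|^2\psi\,dx\,\Big|_\tau^t
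+\int_\tau^t\!\!\int_{\bR^4}|\nabla u|^2\psi\,dz\\
-\int_\tau^t\!\!\int_{\bR^4}\Big\{\frac{|u|^2}2(\psi_t+\Delta\psi)
+\Big(\frac{|u|^2}2+p\Big)u\cdot\nabla\psi+f\cdot u\,\psi\Big\}\,dz.
\end{multline*}
We call $u$ {\em suitable} if
\begin{equation}\label{LEI}
I_\psi(\tau,t)\le0\quad\text{for all }\psi\in\Psi
\text{ and all }\tau\le t.
\end{equation}
This includes the usual local energy inequality, where $\psi$ has
compact support, and the energy inequality between any two times. We
call $u$ a {\em Leray-Hopf solution} if $I_1(\tau,t)\le0$ for all
$t\ge\tau$, when $\tau$ is the initial time and for a.e.\ later $\tau$.

We use centered cylinders and spatial means,
$$
Q(z_0,r)=B(x_0,r)\times(t_0-r^2,t_0+r^2),\quad
[u]_{x_0,r}=\frac1{|B(x_0,r)|}\int_{B(x_0,r)}u\,dx.
$$
The measure $\cP^2$ is the 2-D Hausdorff measure defined by covers with
such cylinders. The {\em singular set} $S(u)$ consists of the points of
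$\bR^4\times(0,\infty)$ in no neighborhood of which $u$ is essentially
bounded.

Our main results are the following.

\begin{theorem}\label{thm1}
For every $a\in H$ there is a residual set $\cG_a\subset\cF_0$ such
that, for each $f\in\cG_a$, problem \eqref{NS} has a suitable weak
solution on $[0,\infty)$.
\end{theorem}

\begin{theorem}\label{thm2}
For every $a\in H$ and every $f\in\cF_0$, in particular for $f=0$,
problem \eqref{NS} has a Leray-Hopf solution $u$ on $[0,\infty)$ with
$\cP^2(S(u))=0$.
\end{theorem}

By a {\em Leray solution} we mean a limit, as in Lemma \ref{lemcomp}
below, of solutions of Leray's regularized system.

\begin{theorem}\label{thm3}
Let $a\in H$ and $f\in\cF_0$. A Leray solution of \eqref{NS} is suitable
if and only if it is right continuous in $L_2$ at every time.
\end{theorem}

We take from the classical theory the following facts on local
solvability, weak-strong uniqueness and stability; see
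\cite{Kato,Serrin}. Recall that $V^1\subset L_4$.

\begin{lemma}\label{lemclass}
Let $b\in V^1$ and $f\in\cF_s$.

(i) For some $T>s$ there is a solution
$u\in C([s,T];V^1)\cap L_2(s,T;V^2)$ with $u(s)=b$. It is smooth on
$(s,T]$, and on $[s,T]$ if $b\in V^\infty$.

(ii) On any interval $[s,T]$ where such a solution exists, it is the
only weak solution with these data satisfying $I_1(s,t)\le0$ for all $t$.

(iii) Suppose $u$ is smooth on $[s,T]$, $b_n\to b$ in $V^1$, and
$f_n\to f$ in $\cF_s$. For large $n$ the corresponding solutions exist
on $[s,T]$. They converge smoothly to $u$ on $(s,T]$, and on $[s,T]$ if
$b_n\to b$ in $V^\infty$.
\end{lemma}

The proof has three steps. In the first, we replace \eqref{LEI} by an
inequality which is preserved by weak limits. For a weak solution with
initial time $s$ put
\begin{gather*}
K(t)=\frac12\|u(t)\|^2-\int_s^t(f,u)\,dt',\\
\ell(\tau,t)=-I_1(\tau,t),\qquad
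\omega(\tau,t)=K(\tau)-\inf_{[\tau,t]}K.
\end{gather*}
The function $K$ is lower semicontinuous, and
$K(\tau)-K(t)=\ell(\tau,t)+\int_\tau^t\|\nabla u\|^2$. We call $\tau$ a
{\em starting time} if, for all $t\ge\tau$ and $\psi\in\Psi$,
\begin{equation}\label{adm}
\ell(\tau,t)\ge0,\qquad
I_\psi(\tau,t)\le N_0\|\nabla\psi\|_\infty\,
\omega(\tau,t)^{1/2}\,\ell(\tau,t).
\end{equation}
Here $N_0$ is an absolute constant fixed in the proof of Lemma
\ref{lemcomp}. If $\tau$ is a starting time, then $K(t)\le K(\tau)$ for
$t\ge\tau$. The solution is {\em admissible} if $s$ and a.e.\ $\tau>s$
are starting times. Suitable solutions are admissible, and admissible
ones are Leray-Hopf. A time $t>s$ is {\em regular} if $u$ is smooth in
a neighborhood of $t$.

\begin{lemma}\label{lemglue}
A weak solution which is admissible on two adjacent closed intervals is
admissible on their union, and their common point is a starting time.
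\end{lemma}

\begin{lemma}\label{lemcomp}
Let $b_n\to b$ in $H$ and $f_n\to f$ in $\cF_s$. Let $u_n$ be admissible
solutions on $[s,\infty)$ with data $b_n$ and forces $f_n$. Then a
subsequence converges to an admissible solution $u$ with datum $b$ and
force $f$, in the sense that $u_n\to u$ in $L_2(\bR^4\times(s,T))$ for
all $T$, and $u_n(t_n)\to u(t)$ weakly whenever $t_n\to t$.

The same holds if $b_n\in V^\infty$ and $u_n$ are the smooth solutions
of Leray's regularized system, in which $u\cdot\nabla u$ is replaced by
$(\rho_n*u)\cdot\nabla u$ with standard mollifiers $\rho_n$. In
particular, admissible solutions exist for all data.
\end{lemma}

\begin{lemma}\label{lemreg}
Let $u$ be admissible on $[s,\infty)$.

(i) The regular times form an open set of full measure, and each of them
is a starting time.

(ii) If $u$ is smooth on $(t-\epsilon,t]$, then $t$ is regular.

(iii) Suppose admissible solutions $u_n$ converge to $u$ as in Lemma
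\ref{lemcomp}, and $u$ is regular on $[t_1,t_2]$. Then on a fixed
neighborhood of $[t_1,t_2]$, $u_n$ is smooth for large $n$ and converges
smoothly to $u$.
\end{lemma}

The first step ends with a sufficient condition for suitability.

\begin{prop}\label{prop1}
An admissible solution for which $K$ is nonincreasing is suitable.
\end{prop}

In the second step we select solutions with nonincreasing $K$. Fix
$a\in H$. In this step and in Section \ref{Sec4}, the times $s$ and $t$,
with or without indices, are nonnegative {\em rational} numbers, while
$\sigma$ and $\tau$ are real. Put
$$
Z_0=\{a\}\times\cF_0,\qquad Z_s=V^\infty\times\cF_s\quad(s>0).
$$
Let $X_s$ be the set of pairs $\xi=(u^\xi,f^\xi)$ such that $u^\xi$ is
admissible on $[s,\infty)$ with force $f^\xi$, and
$$
\pi\xi:=(u^\xi(s),f^\xi)\in Z_s.
$$
We say that $\xi_n\to\xi$ if $\pi\xi_n\to\pi\xi$ and
$u^{\xi_n}\to u^\xi$ in $L_2(\bR^4\times(s,T))$ for all $T$. By Lemma
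\ref{lemcomp}, $X_s$ is a Polish space and $\pi$ is a proper map onto
$Z_s$. In particular, $\pi$ is closed and has compact fibers.

Two pairs {\em agree} on an interval if both their velocities and their
forces coincide there. For $\xi\in X_s$, let $\cR(\xi)$ consist of $s$
and the rational regular times. For $t\in\cR(\xi)$, the restriction of
$\xi$ to $[t,\infty)$ is denoted by $\xi|_t$; it belongs to $X_t$. By
Lemma \ref{lemreg}, the set $\{\xi:t\in\cR(\xi)\}$ is open, and
$\xi\mapsto\xi|_t$ is continuous on it.

Let $Y=(Y_s)$ be a family of closed sets $Y_s\subset X_s$. A
{\em $Y$-restart} of $\xi\in X_s$ at $\sigma>s$ is a pair $\eta\in X_s$
with the same force, which agrees with $\xi$ on $[s,\sigma]$, has
$\sigma$ as a starting time, and satisfies $\eta|_t\in Y_t$ for all
$t\in\cR(\eta)$ with $t>\sigma$. We call $Y$ a {\em system} if the
following hold for all $s$.
\begin{enumerate}
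\item[(Y1)] $\pi(Y_s)=Z_s$.
\item[(Y2)] If $\xi\in Y_s$ and $t\in\cR(\xi)$, then $\xi|_t\in Y_t$.
\item[(Y3)] If $\eta\in X_s$, $s<t\in\cR(\eta)$, $\eta|_t\in Y_t$, and
$\eta$ agrees on $[s,t]$ with an element of $Y_s$, then $\eta\in Y_s$.
\item[(Y4)] Every $Y$-restart of a typical element of $Y_s$ belongs to
$Y_s$.
\end{enumerate}
Condition (Y4) means that there are meager sets $M_t\subset Z_t$ for
which it holds when $\xi$ is called {\em typical} if
$\pi(\xi|_t)\notin M_t$ for all $t\in\cR(\xi)$. The family $X=(X_s)$
itself is a system.

\begin{lemma}\label{lemjoin}
Let $Y$ satisfy (Y1)--(Y3). In (i) and (ii), let $s<t'<t$ and let
$\eta\in X_s$ be regular on $[t',t]$.

(i) If $\eta$ agrees on $[s,t']$ with an element of $Y_s$, and
$\eta|_t\in Y_t$, then $\eta\in Y_s$.

(ii) Suppose $\xi_j\in Y_s$ converge to a pair which agrees with $\eta$
on $[s,t]$, and $\zeta_j\in Y_t$ converge to $\eta|_t$. For large $j$
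there are $\eta_j\in Y_s$ such that $\eta_j\to\eta$, $\eta_j$ agrees
with $\xi_j$ on $[s,t']$, and $\eta_j|_t=\zeta_j$.

(iii) Every $\xi\in X_s$ has a $Y$-restart at every $\sigma>s$.
\end{lemma}

In the situation of (ii) we say that $\eta_j$ {\em joins $\xi_j$ to
$\zeta_j$ at $t$}.

Next we describe two ways to shrink a system. Call $\xi\in Y_s$
{\em robust} if $\pi(O)$ has nonempty interior for every neighborhood
$O$ of $\xi$ in $Y_s$, and put
$$
Y_s^*=\{\xi\in Y_s:\ \xi|_t\text{ is robust in }Y_t
\text{ for all }t\in\cR(\xi)\}.
$$

\begin{lemma}\label{lemstar}
If $Y$ is a system, then so is $Y^*$.
\end{lemma}

For $\xi\in X_s$ and integers $n\ge1$ define
\begin{gather*}
J_n(\xi,\tau)=n\int_\tau^{\tau+1/n}K(\sigma)\,d\sigma-K(\tau),\\
U_{s,n}=\{\xi\in X_s:\ J_n(\xi,\tau)<1/n\text{ whenever }s\le\tau\le n\},
\qquad Y'_s=\bigcap_n\overline{Y_s\cap U_{s,n}}.
\end{gather*}

\begin{lemma}\label{lemprime}
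If $Y$ is a system and $Y^*=Y$, then $Y'$ is a system.
\end{lemma}

Applying these two lemmas to a minimal system, we obtain

\begin{prop}\label{prop2}
For a residual set of $f\in\cF_0$, problem \eqref{NS} has an admissible
solution for which $K$ is nonincreasing.
\end{prop}

In the last step we show that partial regularity survives weak limits.

\begin{prop}\label{prop3}
If suitable weak solutions $u_n$ on $[0,\infty)$ converge to $u$ as in
Lemma \ref{lemcomp}, then $\cP^2(S(u))=0$.
\end{prop}

\section{Proof of Proposition \ref{prop1}}\label{Sec3}

{\bf Proof of Lemma \ref{lemglue}.} Let $\sigma$ be the common point,
let $\tau\le\sigma\le t$, and let $\tau$ be a starting time on the first
interval. Since $K(\sigma)\le K(\tau)$, neither $\omega(\tau,\sigma)$
nor $\omega(\sigma,t)$ exceeds $\omega(\tau,t)$. Both $I_\psi$ and
$\ell$ are additive with respect to the interval. It remains to add the
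inequalities \eqref{adm} for $[\tau,\sigma]$ and $[\sigma,t]$.

\medskip
{\bf Proof of Lemma \ref{lemcomp}.} We mark the quantities belonging to
$u_n$ with the index $n$. The flux term in $I_\psi(\tau,t)$ is
$\cB(u,u,u)$, where
$$
\cB(v,v',v'')=\int_\tau^t\!\!\int_{\bR^4}
\Big\{\frac12(v\cdot v')v''+R_iR_j(v''_iv_j)\,v'\Big\}\cdot\nabla\psi\,dz.
$$
Put $\tilde u_n=u_n$ in the first case of the lemma, and
$\tilde u_n=\rho_n*u_n$ in the second. We define $I^n_\psi$ with the
flux $\cB(u_n,u_n,\tilde u_n)$. In the second case $I^n_\psi\equiv0$,
so that $u_n$ satisfies \eqref{adm} at all times.

The energy inequality gives
\begin{equation}\label{apriori}
\sup_{t\ge s}\|u_n(t)\|^2+\int_s^\infty\|\nabla u_n\|^2\,dt
\le N\Big(\|b_n\|+\int_s^\infty\|f_n\|\,dt\Big)^2 .
\end{equation}
By the equation, $\partial_tu_n$ is bounded in
$L_\infty(s,\infty;W_2^{-4})$. The Arzel\`a-Ascoli and Aubin-Lions
theorems give a subsequence which converges to a weak solution $u$,
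weakly in $H$ uniformly on bounded time intervals, and strongly in $L_2$
on bounded sets of space-time. Now use \eqref{adm} with $\tau=s$ and a
function $\psi(x/R)$ which vanishes for $|x|<R$ and equals one for
$|x|>2R$. For $t\le T$ and $R\ge1$ we get
$$
\int_{|x|>2R}|u_n(t)|^2\,dx\le\int_{|x|>R}|b_n|^2\,dx
+N\int_s^T\|f_n\|_{L_2(|x|>R)}\,dt+\frac{N}{R},
$$
with $N$ independent of $n$ and $R$. Hence $v_n:=u_n-u\to0$ in
$L_2(\bR^4\times(s,T))$. By \eqref{GN}, $v_n$ is bounded in $L_3$, so it
tends to zero in $L_q(\bR^4\times(s,T))$ for $2\le q<3$.

Pass to a further subsequence so that, for $\tau=s$ and for a.e.\
$\tau>s$, $\tau$ is a starting time of every $u_n$ and $v_n(\tau)\to0$
in $H$. Fix such a $\tau$, and fix $t\ge\tau$ and $\psi\in\Psi$.

The form $\cB$ is bounded on $L_{q_1}\times L_{q_2}\times L_{q_3}$ when
$1<q_i<\infty$ and $\sum1/q_i=1$, with norm at most
$N\|\nabla\psi\|_\infty$. Write $\tilde u_n=u+\tilde v_n+o(1)$ in $L_3$,
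where $\tilde v_n$ is $v_n$ or $\rho_n*v_n$. In the expansion of
$\cB(u_n,u_n,\tilde u_n)$, every term that contains both $u$ and one of
$v_n,\tilde v_n$ tends to zero. To see this, approximate $u$ in $L_3$ by
a field in $L_{15/4}$ and use the exponents $15/4$, $5/2$ and $3$.
Expanding the quadratic terms as well, we find
\begin{equation}\label{expand}
I_\psi^n=I_\psi+\frac12\int|v_n(t)|^2\psi(t)\,dx
+\int_\tau^t\!\!\int|\nabla v_n|^2\psi\,dz-\cB(v_n,v_n,\tilde v_n)+o(1).
\end{equation}
For $\psi=1$ this reads
\begin{equation}\label{ell}
\ell=\ell_n+\frac12\|v_n(t)\|^2+\int_\tau^t\|\nabla v_n\|^2\,dt'+o(1).
\end{equation}
Thus $\ell\ge0$, and so $K\le K(\tau)$ on $[\tau,\infty)$.

We have $K_n(\tau)\to K(\tau)$, and $\liminf K_n(t_n)\ge K(t_*)$ whenever
$t_n\to t_*$. Hence $\limsup\omega_n\le\omega$. Next let $t_n\to t_*$ in
$[\tau,t]$. Since $u_n(t_n)\to u(t_*)$ weakly and
$K_n(t_n)\le K_n(\tau)$,
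$$
\limsup\|u_n(t_n)-u(t_*)\|^2\le2\big(K(\tau)-K(t_*)\big)\le2\omega.
$$
The same bound holds for $u(t_n)-u(t_*)$. Therefore
$\limsup_n\sup_{[\tau,t]}\|v_n\|\le3\omega^{1/2}$. By \eqref{GN}, there
is an absolute constant, which we take as $N_0$, such that
$$
|\cB(v_n,v_n,\tilde v_n)|\le N_0\|\nabla\psi\|_\infty\,\omega^{1/2}
\int_\tau^t\|\nabla v_n\|^2\,dt'+o(1).
$$
Together with \eqref{expand} and \eqref{adm} for $u_n$, this gives
$$
I_\psi\le N_0\|\nabla\psi\|_\infty\,\omega^{1/2}
\Big(\ell_n+\int_\tau^t\|\nabla v_n\|^2\,dt'\Big)+o(1).
$$
By \eqref{ell}, the bracket is at most $\ell+o(1)$. So $\tau$ is a
starting time of $u$, with the same constant $N_0$.

\medskip
{\bf Proof of Lemma \ref{lemreg}.} Almost every $\tau$ is a starting
time with $u(\tau)\in V^1$. By Lemma \ref{lemclass}, $u$ is then smooth
on some interval $(\tau,\tau+\epsilon)$. Such a $\tau$ is either regular
or the left end of a component of the set of regular times, and there
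are only countably many components. Thus the regular times have full
measure. If $\tau$ is regular, choose a starting time $\sigma>\tau$ such
that $u$ is smooth on $[\tau,\sigma]$. All $I_\psi$ vanish on this
interval, so $\tau$ is a starting time by Lemma \ref{lemglue}. This
proves (i).

For (ii), continue the smooth solution past $t$ by Lemma
\ref{lemclass}(i), and apply Lemma \ref{lemclass}(ii) from an earlier
regular time.

For (iii), choose $t_0<t_1$ and $t_3>t_2$ such that $u$ is regular on
$[t_0,t_3]$. It suffices to show that every subsequence has a further
subsequence which converges smoothly near $[t_1,t_2]$, on an interval
not depending on the subsequence. Put $t_4=(t_0+t_1)/2$. Along a
subsequence, \eqref{ell} holds with $t=t_4$ and some $\tau\in(t_0,t_4)$.
Here $\ell=0$ and $\ell_n\ge0$, so
$\int_\tau^{t_4}\|\nabla v_n\|^2\to0$. Along a further subsequence there
is a common starting time $\tau'\in(\tau,t_4)$ with
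$u_n(\tau')\to u(\tau')$ in $V^1$. By Lemma \ref{lemclass}, the
convergence is smooth on $[t_4,t_3]$.

\medskip
{\bf Proof of Proposition \ref{prop1}.} Being nonincreasing and lower
semicontinuous, $K$ is right continuous. Hence $u$ is right continuous
in $H$, and $\omega(\tau,t)=K(\tau)-K(t)$. Letting regular times
decrease to $\tau$ in \eqref{adm}, we see that every $\tau$ is a
starting time.

Fix $\tau<t$ and $\delta>0$. Put $t_0=\tau$, and let $t_{i+1}$ be the
first time after $t_i$ at which $K\le K(t_i)-\delta$, or $t$ if this
comes earlier. Then $t_{i+1}>t_i$, and $t$ is reached in finitely many
steps. For $t_i\le t'<t_{i+1}$ we have $\omega(t_i,t')\le\delta$ and
$\ell(t_i,t')\le\ell(t_i,t_{i+1})$. Since $u$ is weakly continuous and
$\psi\ge0$,
$$
I_\psi(t_i,t_{i+1})\le\liminf_{t'\uparrow t_{i+1}}I_\psi(t_i,t')
\le N_0\|\nabla\psi\|_\infty\,\delta^{1/2}\,\ell(t_i,t_{i+1}).
$$
Summation gives
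$I_\psi(\tau,t)\le N_0\|\nabla\psi\|_\infty\delta^{1/2}\ell(\tau,t)$.
Letting $\delta\to0$ proves the proposition.

\section{Proof of Proposition \ref{prop2}}\label{Sec4}

We begin with some properties of $J_n$. The function $K$ is
nonincreasing on the set of regular times. Let $K(\tau+)$ be its limit
as regular times decrease to $\tau$, and put
$$
J(\xi,\tau)=K(\tau+)-K(\tau).
$$
By lower semicontinuity $J\ge0$, and $J=0$ at starting times. Moreover:
\begin{enumerate}
\item[(J1)] $J_n$ increases to $J$ as $n\to\infty$. In particular
$U_{s,n+1}\subset U_{s,n}$.
\item[(J2)] $J_n$ is upper semicontinuous in $(\xi,\tau)$. In particular
$U_{s,n}$ is open.
\item[(J3)] For $\delta>0$, the set $\{\tau:J(\xi,\tau)\ge\delta\}$
contains the limits of its decreasing sequences.
\end{enumerate}
Indeed, (J1) holds because the regular times have full measure. For
(J2), note that $K$ is lower semicontinuous in $(\xi,\tau)$ by Lemma
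\ref{lemcomp}, while its time averages are continuous. For (J3), if
$\tau_j\downarrow\tau$ and $J(\xi,\tau_j)\ge\delta$, then
$$
K(\tau)\le\liminf K(\tau_j)\le\liminf K(\tau_j+)-\delta
\le K(\tau+)-\delta.
$$

\medskip
{\bf Proof of Lemma \ref{lemjoin}.} (i) By (Y1), some element of
$Y_{t'}$ has the same datum and force as $\eta|_{t'}$. By Lemma
\ref{lemclass}(ii), it agrees with $\eta$ on $[t',t]$. Hence (Y3) gives
$\eta|_{t'}\in Y_{t'}$, and a second use of (Y3) gives $\eta\in Y_s$.

(ii) By Lemma \ref{lemreg}, $u^{\xi_j}\to u^\eta$ smoothly on $[t',t]$.
By Lemma \ref{lemclass}, $u^{\zeta_j}\to u^\eta$ smoothly on some
interval $[t,t+\epsilon]$. Seeley's extension operator \cite{Seeley},
applied in the time variable, extends $u^{\zeta_j}-u^\eta$ to fields
$d_j$ which tend to zero smoothly on $[t',t+\epsilon]$. Take a smooth
function $\theta$ of time, equal to $0$ near $t'$ and to $1$ near $t$.
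Let the velocity of $\eta_j$ be $u^{\xi_j}$ before $t'$, $u^{\zeta_j}$
after $t$, and
$$
(1-\theta)\,u^{\xi_j}+\theta\,(u^\eta+d_j)\quad\text{on }[t',t].
$$
It is smooth near $[t',t]$. Define the force on $[t',t]$ by the
equation, and let it be $f^{\xi_j}$ before $t'$ and $f^{\zeta_j}$ after
$t$. These forces converge to $f^\eta$ in $\cF_s$. By Lemma
\ref{lemglue}, $\eta_j\in X_s$. Clearly $\eta_j\to\eta$, and
$\eta_j\in Y_s$ by (i).

(iii) Take $b_j\in V^\infty$ with $b_j\to u^\xi(\sigma)$ in $H$. Solve
the equations with force $f^\xi$ and datum $b_j$ at time $\sigma$. The
solution is smooth up to a rational time $t_j>\sigma$, and we may assume
$t_j\to\sigma$. Continue it after $t_j$ by an element of $Y_{t_j}$ with
force $f^\xi$. By Lemmas \ref{lemglue} and \ref{lemcomp}, a subsequence
converges to an admissible solution on $[\sigma,\infty)$ with datum
$u^\xi(\sigma)$. Its restriction to $[t,\infty)$, for any rational
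regular time $t$, lies in $Y_t$. This follows from Lemma
\ref{lemreg}(iii), (Y2) and the closedness of $Y_t$. Gluing this
solution to $\xi$ at $\sigma$ gives a $Y$-restart.

\medskip
{\bf Proof of Lemma \ref{lemstar}.} Since $\pi$ is closed, the image of
a closed subset of $Y_t$ either has interior points or is nowhere dense.
So the elements of $Y_t$ that are not robust form a countable union of
relatively open sets $O_{t,i}$, each with $\pi(O_{t,i})$ nowhere dense.
Thus $Y^*_s$ is obtained from $Y_s$ by removing the countably many
relatively open sets
\begin{equation}\label{removed}
\{\xi\in Y_s:\ t\in\cR(\xi),\ \xi|_t\in O_{t,i}\}.
\end{equation}
In particular it is closed. Property (Y2) is immediate.

{\em Property (Y1).} Let $P$ be what remains of $Y_s$ after finitely
many of the sets \eqref{removed} are removed. We claim that $\pi(P)$ is
dense. Since $\pi(P)$ is closed, it is then all of $Z_s$, and (Y1)
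follows from the compactness of the fibers.

Let $\cV\subset Z_s$ be open and nonempty. It suffices to consider times
$s=t_0<\dots<t_m$ and closed nowhere dense sets $\cN_k\subset Z_{t_k}$,
and to find $\xi\in Y_s$ with $\pi\xi\in\cV$ such that, for each $k$,
\begin{equation}\label{avoid}
t_k\notin\cR(\xi)\quad\text{or}\quad\pi(\xi|_{t_k})\notin\cN_k.
\end{equation}
For $k=0$ this can be arranged by (Y1). Suppose that $\xi$ satisfies
\eqref{avoid} for $k<l$. If $t_l\notin\cR(\xi)$, we keep $\xi$.
Otherwise, by (Y1), choose $\zeta_j\in Y_{t_l}$ with
$\pi\zeta_j\notin\cN_l$ and $\pi\zeta_j\to\pi(\xi|_{t_l})$. By
properness we may assume that $\zeta_j\to\zeta$. Let $\eta$ follow $\xi$
up to $t_l$ and $\zeta$ afterwards. It has the same force as $\xi$, and
it is regular at $t_l$. Let $\eta_j$ join $\xi$ to $\zeta_j$ at $t_l$,
with $t'>t_{l-1}$. Then $\eta_j$ agrees with $\xi$ on $[s,t']$, and its
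force tends to $f^\xi$. For large $j$, therefore, $\pi\eta_j\in\cV$ and
$\eta_j$ satisfies \eqref{avoid} for all $k\le l$. The claim follows by
induction.

{\em Property (Y3).} Let $\eta$ agree on $[s,t]$ with $\xi\in Y_s^*$,
where $s<t\in\cR(\eta)$ and $\eta|_t\in Y_t^*$. Then $\eta\in Y_s$. We
must show that $\eta|_{t_1}$ is robust for $t_1\in\cR(\eta)$ with
$t_1<t$. Replacing $s$ by $t_1$, we only have to show that $\eta$ is
robust.

Let $O$ be a neighborhood of $\eta$ in $Y_s$. Let $O_j$ be the ball of
radius $1/j$ about $\eta|_t$ in $Y_t$, for a fixed metric. As $\eta|_t$
is robust, there is $\zeta_j\in O_j$ such that $\pi\zeta_j$ is an
interior point of $\pi(O_j)$. Let $\eta_j$ join $\xi$ to $\zeta_j$ at
$t$, and put $h_j=f^{\eta_j}-f^\xi$. This field vanishes on $[s,t']$.

Fix a large $j$, and let $\hat\xi\in Y_s$ be close to $\xi$. We build a
solution $\hat\eta$ with force $\hat f=f^{\hat\xi}+h_j$. On $[s,t']$ it
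follows $\hat\xi$, and on $[t',t]$ it is the smooth solution with force
$\hat f$. By Lemmas \ref{lemclass} and \ref{lemreg}, the latter exists,
and it tends smoothly to $u^{\eta_j}$ as $\hat\xi\to\xi$. Hence the pair
formed by its value at $t$ and the restriction of $\hat f$ to
$[t,\infty)$ lies in $\pi(O_j)$, if $\hat\xi$ is close enough to $\xi$.
We continue after $t$ by a corresponding element of $O_j$. By Lemma
\ref{lemjoin}(i), $\hat\eta\in Y_s$, and
$$
\pi\hat\eta=\pi\hat\xi+(0,h_j).
$$
As $\hat\xi\to\xi$, we have $\pi\hat\eta\to\pi\eta_j$, and the velocity
of $\hat\eta$ tends to that of $\eta_j$ on $[s,t]$, while
$\hat\eta|_t$ stays in $O_j$. So, if $j$ was chosen large enough, then
$\hat\eta\in O$ for all $\hat\xi$ in some neighborhood $\hat O$ of
$\xi$. Thus $\pi(O)$ contains a translate of $\pi(\hat O)$. This set has
interior points because $\xi$ is robust.

{\em Property (Y4).} We use the meager sets
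$M_t^*=M_t\cup\bigcup_i\pi(O_{t,i})$. Let $\xi\in Y_s^*$ be typical with
respect to them, and let $\eta$ be a $Y^*$-restart of $\xi$ at $\sigma$.
Then $\eta\in Y_s$ by (Y4) for $Y$. Let $t\in\cR(\eta)$. If $t>\sigma$,
then $\eta|_t$ is robust by the definition of a $Y^*$-restart. If
$t\le\sigma$, then $t\in\cR(\xi)$ by Lemma \ref{lemreg}(ii), and
$\pi(\eta|_t)=\pi(\xi|_t)\notin M_t^*$. So again $\eta|_t$ is robust.
The lemma is proved.

\medskip
{\bf Proof of Lemma \ref{lemprime}.} First we show that the typical
elements are dense in $Y_s$. Let $\cN\subset Z_t$ be closed and nowhere
dense. The set
$$
\{\xi\in Y_s:\ t\in\cR(\xi),\ \pi(\xi|_t)\in\cN\}
$$
is relatively closed in the open set where $t\in\cR(\xi)$. It has no
interior points. Indeed, since $\xi|_t$ is robust, there are
$\zeta_j\to\xi|_t$ in $Y_t$ with $\pi\zeta_j\notin\cN$; if $t>s$, we
join $\xi$ to $\zeta_j$ at $t$. So this set is nowhere dense, and the
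assertion follows from Baire's theorem.

By (J1), $\xi\in Y_s'$ if and only if $\xi$ is the limit of a sequence
$\xi_j\in Y_s\cap U_{s,j}$. The sets $Y_s'$ are closed, and (Y2) follows
from the continuity of restriction.

{\em Property (Y1).} By properness, it suffices to show that
$\pi(Y_s\cap U_{s,n})$ is dense for every $n$. Let $\cV\subset Z_s$ be
open and nonempty. By \eqref{apriori} we may shrink $\cV$ so that $K$ is
uniformly bounded for all $\xi$ with $\pi\xi\in\cV$. We construct
$\xi_i\in Y_s$ and $t_i\in\cR(\xi_i)$ such that
\begin{equation}\label{ind}
\pi\xi_i\in\cV,\qquad \xi_i|_{t_i}\text{ is typical},\qquad
J(\xi_i,\cdot)<1/n\ \text{ on }[s,t_i].
\end{equation}
To start, let $t_0=s$ and let $\xi_0$ be a typical element of
$Y_s\cap\pi^{-1}(\cV)$.

If $J(\xi_i,\cdot)<1/n$ at all times, then $\xi_i\in U_{s,n}$ by (J1),
and we stop. Otherwise, by (J3), there is a first time $\sigma>t_i$ with
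$J(\xi_i,\sigma)\ge1/n$. Let $\eta$ be a $Y$-restart of $\xi_i$ at
$\sigma$. Then $\eta|_{t_i}$ is a $Y$-restart of the typical element
$\xi_i|_{t_i}$, so $\eta\in Y_s$ by (Y4) and (Y3). Since
$J(\eta,\sigma)=0$, property (J3) gives a time $t_{i+1}\in\cR(\eta)$,
$t_{i+1}>\sigma$, such that $J(\eta,\cdot)<1/n$ on $[s,t_{i+1}]$. Moreover,
$$
K^\eta(t_{i+1})\le K^{\xi_i}(\sigma)\le K^{\xi_i}(\sigma+)-1/n
\le K^{\xi_i}(t_i)-1/n.
$$
Take typical $\zeta_j\to\eta|_{t_{i+1}}$, and let $\eta_j$ join $\eta$
to $\zeta_j$ at $t_{i+1}$. Then $\eta_j$ agrees with $\eta$ on $[s,t']$
and is regular on $[t',t_{i+1}]$. For large $j$, the pair
$\xi_{i+1}:=\eta_j$ therefore satisfies \eqref{ind} with $i+1$ in place
of $i$, and
$$
K^{\xi_{i+1}}(t_{i+1})\le K^{\xi_i}(t_i)-1/(2n).
$$
Since $K$ is bounded, the construction stops after finitely many steps.

{\em Property (Y3).} We make an observation that will be used twice.
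In Lemma \ref{lemjoin}(ii), suppose that $\xi_j\in U_{s,j}$, and that
$\zeta_j\in U_{t,n}$ for all large $j$. Then
\begin{equation}\label{obs}
\eta_j\in U_{s,n}\quad\text{for all large }j.
\end{equation}
Indeed, for $\tau\le t'-1/j$ we have
$J_n(\eta_j,\tau)\le J_j(\eta_j,\tau)=J_j(\xi_j,\tau)$ if $j\ge n$. The
times in $[t'-1/j,t]$ are regular for $\eta_j$ when $j$ is large, so
$J_n\le0$ there. For $\tau\ge t$ we have
$J_n(\eta_j,\tau)=J_n(\zeta_j,\tau)$.

Now let $\eta$ agree on $[s,t]$ with $\xi\in Y'_s$, where
$s<t\in\cR(\eta)$ and $\eta|_t\in Y_t'$. Choose
$\xi_j\in Y_s\cap U_{s,j}$ tending to $\xi$ and
$\zeta_j\in Y_t\cap U_{t,j}$ tending to $\eta|_t$, and join them at $t$.
By \eqref{obs}, $\eta\in\overline{Y_s\cap U_{s,n}}$ for every $n$.

{\em Property (Y4).} We keep the sets $M_t$. Let $\xi\in Y_s'$ be
typical, and let $\eta$ be a $Y'$-restart of $\xi$ at $\sigma$. By (Y4)
for $Y$, we have $\eta\in Y_s$. Fix $n$. Since $J_n(\eta,\sigma)\le0$,
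property (J2) allows us to choose $t_1,t_2\in\cR(\eta)$ with
$s<t_1<\sigma<t_2$ such that
\begin{equation}\label{window}
J_n(\eta,\cdot)<1/n\quad\text{on }[t_1,t_2].
\end{equation}
As $\eta|_{t_2}\in Y'_{t_2}$, there are $\zeta_j\in Y_{t_2}\cap U_{t_2,j}$
tending to $\eta|_{t_2}$. Let $\zeta_j'\in Y_{t_1}$ join $\eta|_{t_1}$
to $\zeta_j$ at $t_2$. Then $\zeta'_j\to\eta|_{t_1}$. For large $j$ we
have $\zeta_j'\in U_{t_1,n}$: the required inequality holds on
$[t_1,t_2]$ by \eqref{window} and (J2), and after $t_2$ by the choice of
$\zeta_j$. Finally, take $\xi_j\in Y_s\cap U_{s,j}$ tending to $\xi$,
and join $\xi_j$ to $\zeta_j'$ at $t_1$. By \eqref{obs},
$\eta\in\overline{Y_s\cap U_{s,n}}$. Since $n$ is arbitrary,
$\eta\in Y_s'$. The lemma is proved.

\medskip
{\bf Proof of Proposition \ref{prop2}.} Order the systems by inclusion,
and consider a chain of them. There are countably many spaces $X_s$,
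each with a countable base. Hence the intersection of the chain is the
intersection of a countable subchain. This intersection is a system.
Property (Y1) holds by the compactness of the fibers, (Y2) and (Y3) are
obvious, and for (Y4) we take the union of the countably many meager
sets. By Zorn's lemma there is a minimal system $Y$.

Lemma \ref{lemstar} gives $Y^*=Y$, and then Lemma \ref{lemprime} gives
$Y'=Y$. So every $Y_0\cap U_{0,n}$ is open and dense in $Y_0$, and
$$
\cG=Y_0\cap\bigcap_nU_{0,n}
$$
is a dense $G_\delta$ subset of the Polish space $Y_0$. If $\xi\in\cG$,
then $J(\xi,\cdot)\equiv0$ by (J1). For $\tau<\sigma$ we can pick a
regular time between them, and we get $K(\sigma)\le K(\tau+)=K(\tau)$.
Thus $K$ is nonincreasing.

It remains to show that $\pi(\cG)$ is residual in $Z_0$. This set is
analytic, so it has the Baire property \cite[Theorem 21.6]{Ke}. If it
were not residual, there would be a nonempty open set $\cV$ and closed
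nowhere dense sets $\cN_i$ with $\pi(\cG)\cap\cV\subset\bigcup_i\cN_i$.
All elements of $Y_0$ are robust, so each $Y_0\cap\pi^{-1}(\cN_i)$ is
nowhere dense in $Y_0$. These sets and the meager set $Y_0\setminus\cG$
cover $Y_0\cap\pi^{-1}(\cV)$, which is open in $Y_0$ and nonempty by
(Y1). This contradicts Baire's theorem and proves the proposition.

\section{Proof of Theorems \ref{thm1}--\ref{thm3}}\label{Sec5}

{\bf Proof of Theorem \ref{thm1}.} Combine Propositions \ref{prop2} and
\ref{prop1}.

\medskip
{\bf Proof of Theorem \ref{thm3}.} A Leray solution is admissible by
Lemma \ref{lemcomp}. If it is right continuous, then $K(\tau+)=K(\tau)$
for all $\tau$. As above, $K$ is nonincreasing, and Proposition
\ref{prop1} applies. Conversely, the energy inequality from $\tau$ and
weak continuity give right continuity at $\tau$.

\medskip
For Proposition \ref{prop3} we need the usual scale invariant
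quantities. For $Q=Q(z_0,r)\subset\bR^4\times(0,\infty)$, put
\begin{gather*}
A(r)=\frac1{r^2}\sup_{|t-t_0|<r^2}\int_{B(x_0,r)}|u|^2\,dx,\qquad
E(r)=\frac1{r^2}\int_Q|\nabla u|^2\,dz,\\
C(r)=\frac1{r^3}\int_Q|u|^3\,dz,\qquad
D(r)=\frac1{r^3}\int_Q|p-[p]_{x_0,r}|^{3/2}\,dz,\\
G(r)=\frac1{r^3}\int_Q|u-[u]_{x_0,r}|^3\,dz.
\end{gather*}
The H\"older and Sobolev-Poincar\'e inequalities give
\begin{equation}\label{e1}
G\le NA^{1/2}E,\qquad C\le N(A+E)^{3/2}.
\end{equation}
For $0<\theta\le1/2$ we have
\begin{equation}\label{e2}
\begin{split}
C(\theta r)&\le N\theta C(r)+N\theta^{-3}G(r),\\
D(\theta r)&\le N\theta^{5/2}D(r)+N\theta^{-3}G(r).
\end{split}
\end{equation}
For the first inequality, write $u=[u]_{x_0,r}+v$. For the second, note
that $p-R_iR_j(1_{B(x_0,r)}v_iv_j)$ is harmonic in $B(x_0,r)$, and use
the Calder\'on-Zygmund estimate and the interior gradient estimate for
harmonic functions. If $u$ is suitable, then \eqref{LEI} with a
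standard cut-off function gives
\begin{equation}\label{e3}
A(r/2)+E(r/2)\le N\big[C^{2/3}(r)+C(r)+D(r)+(r^3\|f\|_\infty)^{3/2}\big].
\end{equation}

The next lemma is a version of the regularity criteria in
\cite{DD,DG,WW}, and it uses the backward heat kernel in the same way as
\cite{DD}. We include a proof because the uniformity of the bound is
essential for us.

\begin{lemma}\label{lemeps}
There are absolute constants $\epsilon_0,N>0$ with the following
property. If $u$ is suitable and
$C(r)+D(r)+r^3\|f\|_\infty\le\epsilon_0$ for the cylinder $Q(z_0,r)$,
then $|u|\le N/r$ a.e.\ in $Q(z_0,r/4)$.
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. Let $z_1\in Q(z_0,1/4)$, and center all
quantities at $z_1$. By \eqref{e3}, $(A+E+D)(1/4)\le N\epsilon_0^{2/3}$.
Fix a cut-off function $\chi$ of $Q(0,1)$ equal to one on $Q(0,1/2)$,
and let $\chi_\rho$ be its rescaling to $Q(z_1,\rho)$. Let $\Gamma(x,t)$
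be the heat kernel, extended by zero for $t<0$. For
$\rho,\theta\le1/4$, use \eqref{LEI} up to times
$t\le t_1+\theta^2\rho^2$ with
$$
\psi=\chi_\rho\,\Gamma(x-x_1,\,t_1+2\theta^2\rho^2-t).
$$
For these times, $\psi\ge(\theta\rho)^{-4}/N$ on $Q(z_1,\theta\rho)$, and
$$
\psi\le N(\theta\rho)^{-4},\quad|\nabla\psi|\le N(\theta\rho)^{-5},\quad
|\psi_t+\Delta\psi|\le N\rho^{-6}.
$$
We obtain
$$
(A+E)(\theta\rho)\le N\theta^2A(\rho)
+N\theta^{-3}\big[C(\rho)+D(\rho)+(\rho^3\|f\|_\infty)^{3/2}\big].
$$
By \eqref{e1} and \eqref{e2}, the quantity
$\Theta(\rho)=(A+E+\theta^{-5}D)(\rho)+\rho^3\|f\|_\infty$ satisfies
$$
\Theta(\theta\rho)\le N\theta^2\Theta(\rho)+N\theta^{-8}\Theta(\rho)^{3/2}.
$$
Fix $\theta$ with $2N\theta^2\le\theta^{7/4}$, and then take
$\epsilon_0$ small. Iteration gives $(C+D)(\rho)\le N\rho^{7/4}$ for
$\rho\le1/4$. By H\"older's inequality,
\begin{equation}\label{morrey}
\int_{Q(z_1,\rho)}\big(|u|^2+|p-[p]_{x_1,\rho}|\big)\,dz\le N\rho^{31/6}.
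\end{equation}

Let $\rho_j=2^{-j-2}$ and $\Gamma_1(z)=\Gamma(z_1-z)$. Then
$(\partial_t+\Delta)(\Gamma_1\chi_{\rho_j})=\kappa_j-\delta_{z_1}$, where
$\kappa_j$ is smooth and supported in $Q(z_1,\rho_j)$,
$|\kappa_j|\le N\rho_j^{-6}$, and $\int\kappa_j\,dz=1$. Test the
equation with $\Gamma_1(\chi_{\rho_j}-\chi_{\rho_{j+1}})$. This function
is smooth, it is bounded by $N\rho_j^{-4}$, and its gradient is bounded
by $N\rho_j^{-5}$. By \eqref{morrey},
$$
\Big|\int u\,(\kappa_j-\kappa_{j+1})\,dz\Big|\le N\rho_j^{1/6}.
$$
Summing over $j\ge0$, we get $|u(z_1)|\le N$ whenever $z_1$ is a
parabolic Lebesgue point of $u$.
\end{proof}

{\bf Proof of Proposition \ref{prop3}.} Put $v_n=u_n-u$. By
\eqref{apriori} and \eqref{GN}, we may assume that
$$
|\nabla u_n|^2\,dz\to\mu,\qquad|v_n|^3\,dz\to\nu
$$
weakly as measures on $\bR^4\times(0,\infty)$, with $\mu$ and $\nu$
finite. Let $\bar A$, $\bar E$, $\bar G$ and $\Phi$ be the upper limits,
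as $n\to\infty$, of $A$, $E$, $G$ and $C+D$ for $u_n$. They are finite
for each $r$. The quantities without a bar will refer to $u$. By weak
convergence $A\le\bar A$, and \eqref{e2} gives
\begin{equation}\label{Phi}
\Phi(\theta r)\le N\theta\Phi(r)+N\theta^{-3}\bar G(r).
\end{equation}

We recall a consequence of the Vitali covering lemma. If $\lambda$ is a
finite measure, $O$ is open, and
$\limsup_{r\to0}r^{-2}\lambda(Q(z,r))>\delta$ at every point of a set
$\Lambda\subset O$, then
\begin{equation}\label{vitali}
\cP^2(\Lambda)\le N\delta^{-1}\lambda(O).
\end{equation}
Let $\Sigma$ be the Borel set of points where
$\limsup_{r\to0}r^{-2}\mu(Q(z,r))<\infty$. By \eqref{vitali}, its
complement is $\cP^2$-null. It remains to prove that
$\cP^2(S(u)\cap\Sigma)=0$.

{\em Bounds at points of $\Sigma$.} Let $z\in\Sigma$. Then
$\bar E(r)\le M$ for some $M$ and all small $r$. Apply \eqref{Phi} with
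$r/2$ in place of $r$, and use \eqref{e1}, \eqref{e3} and the bound
$\Phi(r/2)\le N\Phi(r)$. For small $r$ we get
$$
\Phi(\theta r/2)\le N\theta\Phi(r)+N\theta^{-3}M\big(1+\Phi(r)\big)^{1/2}.
$$
With $\theta$ small, Young's inequality and iteration show that
$\Phi(r)$ stays bounded as $r\to0$. By \eqref{e3}, so does $\bar A(r)$.

{\em The measure $\nu$ vanishes on $\Sigma$.} For
$\phi\in C_0^\infty(Q(z,r))$, the H\"older and Sobolev inequalities give
$$
\int\phi^2|v_n|^3\,dz\le N\sup_{t}\|v_n\|_{L_2(B(x,r))}
\int|\nabla(\phi v_n)|^2\,dz,
$$
where the supremum is over the time interval of the cylinder. Since
$v_n\to0$ in $L_2$, it follows that
\begin{equation}\label{conc}
\nu\le Nr\,\bar A(r)^{1/2}\,\mu\quad\text{as measures on }Q(z,r).
\end{equation}
Given $\delta>0$, we can therefore cover $\Sigma$ by countably many open
cylinders on which $\nu\le\delta\mu$. Hence
$\nu(\Sigma)\le\delta\mu(\Sigma)$, and so $\nu(\Sigma)=0$.

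{\em Conclusion.} Consider the finite measure
$$
\lambda(\Lambda)=\mu(\Lambda\setminus\Sigma)+\int_\Lambda|\nabla u|^2\,dz.
$$
The set $S(u)$ has Lebesgue measure zero by Lemma \ref{lemreg}(i). Thus
$\lambda(S(u)\cap\Sigma)=0$. By \eqref{vitali} and outer regularity,
$\cP^2$-almost every $z\in S(u)\cap\Sigma$ satisfies
\begin{equation}\label{dens}
r^{-2}\lambda(Q(z,r))\to0\quad\text{as }r\to0.
\end{equation}
We show that in fact no such point exists. At such a point $\bar A$ is
bounded, so \eqref{conc} and $\nu(\Sigma)=0$ give
$$
\nu(Q(z,2r))=\nu(Q(z,2r)\setminus\Sigma)\le Nr\,\lambda(Q(z,2r))=o(r^3),
$$
with $N$ depending on $z$. Also $E(r)\to0$ by \eqref{dens}. Hence, by
\eqref{e1},
$$
\bar G(r)\le Nr^{-3}\nu(Q(z,2r))+NA(r)^{1/2}E(r)\to0.
$$
Since $\Phi$ is bounded, \eqref{Phi} with small $\theta$ implies that
$\Phi(r)\to0$. The forces are uniformly bounded. So for some fixed
$r>0$, Lemma \ref{lemeps} applies to $u_n$ for all large $n$. It gives
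$|u_n|\le N/r$ a.e.\ in $Q(z,r/4)$, and the same bound holds for $u$.
This contradicts $z\in S(u)$. The proposition is proved.

\medskip
{\bf Proof of Theorem \ref{thm2}.} The set $\cG_a$ of Theorem \ref{thm1}
is dense in $\cF_0$. Choose $f_n\in\cG_a$ with $f_n\to f$, and let $u_n$
be suitable weak solutions with datum $a$ and forces $f_n$. By Lemma
\ref{lemcomp}, a subsequence converges to an admissible solution $u$ of
\eqref{NS}. It is a Leray-Hopf solution, and $\cP^2(S(u))=0$ by
Proposition \ref{prop3}.

\end{document}
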